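\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\opA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\one}{\mathbf{1}}
\newcommand{\data}{\textit{\texttt{data}}}

\title[Calder\'on--Zygmund estimates for vectorial problems]{Calder\'on--Zygmund estimates and measure data vectorial problems of $p$-Laplace type}
\author{Claude}
\date{Autonomous unpublished manuscript}

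\begin{document}

\begin{abstract}
We study second-order regularity of very weak solutions to the $p$-Laplace system with a vector-valued measure $\mu$ as the datum. For $p>4-2\sqrt2$ we prove that the derivative of the flux $|Du|^{p-2}Du$ is locally in $L^\gamma$ whenever $\mu$ is, for all $\gamma$ between $1$ and an exponent larger than $2$, and that it is locally in weak-$L^1$ for every measure. Below $\gamma=2$ such estimates were known only for a single equation. For $p\ge2$ we also prove that the derivative of the flux belongs to the local Hardy space $\cH^1$ if and only if the datum does, which is new already in the scalar case.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theorems of Calder\'on and Zygmund~\cite{CZ}, completed at the endpoint by Fefferman and Stein~\cite{FS}, say that the Hessian of a function is as integrable as its Laplacian. This holds in $L^\gamma$ for $1<\gamma<\infty$ and in the Hardy space $\cH^1$, while a measure produces a Hessian in weak-$L^1$. Our goal is a counterpart of these facts for maps $u:\Omega\to\R^m$ solving
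\begin{equation}\label{eq:main}
-\dv\big(|Du|^{p-2}Du\big)=\mu\quad\text{in }\ \Omega\subset\R^n,
\end{equation}
where $\mu$ is an $\R^m$-valued Radon measure. The Hessian is replaced by the derivative of the flux $\sigma_u=|Du|^{p-2}Du$. Since \eqref{eq:main} need not have a solution of finite energy, we work with solutions obtained by approximation, which go back to~\cite{BG}.

For a single equation the problem has a long history. Mingione~\cite{Min07} discovered that $Du$ is fractionally differentiable. Avelin, Kuusi and Mingione~\cite{AKM} proved that $\sigma_u\in W^{s,1}_\loc$ for every $s<1$ when $p>2-1/n$; see also~\cite{BDW} for the plane. Cianchi and Maz'ya~\cite{CM18} showed that $\mu\in L^2$ gives $\sigma_u\in W^{1,2}_\loc$. Very recently De~Filippis, Kuusi and Mingione~\cite{DKM} obtained, for equations with general $p$-growth vector fields and all $p>1$, the $L^\gamma$ estimates for $1<\gamma<2+\sigma_0$ with some $\sigma_0>0$, the weak-$L^1$ estimate for measures, and the $L^1$ estimate for data in $L\log L$. That paper is the closest to ours.

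For systems the quadratic estimate is known. It was proved in~\cite{CM19} for $p>3/2$, and by Balci, Cianchi, Diening and Maz'ya~\cite{BCDM} for $p>4-2\sqrt2\approx1.17$. With measure data there are pointwise potential estimates for $u$ and $Du$~\cite{KM18,CYZG,CKW}. To our knowledge, however, neither the theorems of~\cite{DKM} nor the differentiability result of~\cite{AKM} were available for $m\ge2$, and the $\cH^1$ estimate was not available even for $m=1$. We prove the former in the whole range of $p$ covered by~\cite{BCDM}, and the latter for $p\ge2$.

Let us explain the obstacle. The idea of~\cite{DKM}, which we borrow, is to compare $u$ with a minimizer $v$ of
\begin{equation}\label{eq:pen}
v\mapsto\int\tfrac1p|Dv|^p+\lambda|v-u|\,dx .
\end{equation}
This function has a datum bounded by $\lambda$, and in the scalar case $|\{u\neq v\}|\le\|\mu\|_{L^1}/\lambda$. The last bound is an $L^1$-contraction property, of the kind obtained by testing with the sign of $u-v$. For maps the same test requires
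\[(|\xi|^{p-2}\xi-|\zeta|^{p-2}\zeta):\Pi(\xi-\zeta)\ge0\]
for orthogonal projections $\Pi$ of $\R^m$. This is false when $m\ge2$ and $p\ne2$.

We replace the contraction by a pointwise argument. Its engine is the measure data harmonic approximation of Kuusi and Mingione~\cite{KM18}, which Chlebicka, Youn and Zatorska-Goldstein~\cite{CYZG} developed for Orlicz growth and iterated on concentric balls to get Wolff potential estimates. We apply the same scheme to the pair $(u,v)$. On a ball where $\mu$ is small compared with $\lambda$ and the two fluxes are close, the pair is near a limit pair whose members coincide on a smaller ball. Therefore closeness of the fluxes passes from each scale to the next, and they agree at the center.

To reach $\cH^1$ we need harmonic approximation for data that are merely bounded in $L^1$ and small as distributions. This is Theorem~\ref{theo:approx}. Among the classical tools we use Whitney-type modifications in the spirit of~\cite{AF,Lewis}, the local energy method for dead cores~\cite{ADS}, and a level set argument in the style of~\cite{CP}.

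The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:prelim} collects the background. Section~\ref{sec:approx} is devoted to the harmonic approximation. The comparison estimate and the proofs of the main theorems are in Section~\ref{sec:proofs}. A truncation lemma is proved in the Appendix.

\section{Main results and their consequences}\label{sec:results}

\subsection{The statement of the problem}\

\noindent\underline{\it Essential notation.} For $\xi\in\R^{m\times n}$ we put $\opA(\xi)=|\xi|^{p-2}\xi$, with the Frobenius norm, and we write $\sigma_u=\opA(Du)$. By $M$ we denote the centered Hardy--Littlewood maximal operator and by $L^{\gamma,t}$ the Lorentz spaces. For an integrable $F$ with mean value $(F)_{B_r}$ we set
\[
E(F;B_r)=\frac1r\fint_{B_r}|F-(F)_{B_r}|\,dx,\qquad F^\sharp_R(x)=\sup_{0<r\le R}E(F;B_r(x)).
\]
The size of a datum, with its cancellations taken into account, is measured by
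\[
[\mu]_{B_r}=\sup\Big\{\frac{|\langle\mu,\vp\rangle|}{|B_r|}:\ \vp\in C_c^\infty(B_r,\R^m),\ |D\vp|\le\frac1r\Big\},\qquad
\cN_R\mu(x)=\sup_{0<r\le R}[\mu]_{B_r(x)} .
\]
We write $\mu\in\cH^1_\loc(\Omega)$ if $\mu\in L^1_\loc(\Omega)$ and $\cN_{R/4}\mu\in L^1(B_{3R/2})$ whenever $B_{2R}\Subset\Omega$. By the atomic decomposition, this is the case if $\mu$ locally agrees with elements of $\cH^1(\R^n)$.

\medskip
\noindent\underline{\it Assumption {\bf (A)}.} The set $\Omega\subset\R^n$, $n\ge2$, is open and $\mu$ is an $\R^m$-valued Radon measure on $\Omega$. Either $m=1$ and $p>1$, or $m\ge2$ and $p>4-2\sqrt2$. We abbreviate $\data=(n,m,p)$.

\medskip
\noindent\underline{\it Solutions Obtained as a Limit of Approximation.} Let $u:\Omega\to\R^m$ be measurable and approximately differentiable a.e., with approximate gradient $Du$, and let $|u|^{p-1}+|Du|^{p-1}\in L^1_\loc(\Omega)$. We call $u$ a SOLA to~\eqref{eq:main} if there are weak solutions $u_j\in W^{1,p}_\loc(\Omega,\R^m)$ with data $\mu_j\in L^\infty_\loc(\Omega,\R^m)$ such that
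\[
|u_j-u|^{p-1}+|Du_j-Du|^{p-1}\to0\ \text{ in }L^1_\loc(\Omega),\qquad\limsup_{j\to\infty}\int_B|\mu_j|\,dx\le|\mu|(\overline B)
\]
for all balls $B\Subset\Omega$, and $\mu_j\rightharpoonup\mu$ locally as measures; cf.~\cite{KM18,DKM}.

Then $\sigma_{u_j}\to\sigma_u$ in $L^1_\loc$, so \eqref{eq:main} holds in the sense of distributions. If $p\ge2$, then $u\in W^{1,p-1}_\loc$. A weak solution of class $W^{1,p}_\loc$ is a SOLA on each ball $B\Subset\Omega$: one mollifies $\mu=-\dv\sigma_u$ and solves the Dirichlet problem with the boundary values of $u$. We stress that the results below concern every SOLA.

\subsection{Main results}
Throughout the paper $q=q(\data)>2$ is the exponent from Lemma~\ref{lem:bdd}.

\begin{theo}[Calder\'on--Zygmund estimates]\label{theo:CZ}
Under Assumption {\bf (A)} let $u$ be a SOLA to~\eqref{eq:main} and let $B_{2R}\Subset\Omega$.
\begin{enumerate}[\rm(i)]
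\item If $\mu\in L^\gamma_\loc(\Omega)$ with $1<\gamma<q$, then $\sigma_u\in W^{1,\gamma}_\loc(\Omega)$ and, with $c=c(\data,\gamma)$,
\[
\Big(\fint_{B_R}|D\sigma_u|^\gamma dx\Big)^{1/\gamma}\le c\Big(\fint_{B_{2R}}|\mu|^\gamma dx\Big)^{1/\gamma}+c\,E(\sigma_u;B_{2R}).
\]
\item For every measure $\mu$ the flux is approximately differentiable a.e.\ and, with $c=c(\data)$,
\[
\sup_{\lambda>0}\lambda\,\big|\{x\in B_R:|D_{\rm ap}\sigma_u|>\lambda\}\big|\le c\,|\mu|(B_{2R})+c\,R^nE(\sigma_u;B_{2R}).
\]
\item If $\mu$ belongs locally to $L\log L$, then $\sigma_u\in W^{1,1}_\loc(\Omega)$.
\end{enumerate}
\end{theo}

All three assertions come from one inequality between maximal functions.

\begin{theo}[Maximal estimate]\label{theo:max}
Under Assumption {\bf (A)} let $u$ be a SOLA to~\eqref{eq:main} and let $B_{2R}\Subset\Omega$. If $0<\gamma<q$ and $0<t\le\infty$, then for $c=c(\data,\gamma,t)$ we have
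\[
\big\|(\sigma_u)^\sharp_{R/4}\big\|_{L^{\gamma,t}(B_{5R/4})}\le c\,\big\|M(\one_{B_{3R/2}}|\mu|)\big\|_{L^{\gamma,t}(B_{3R/2})}+c\,R^{n/\gamma}E(\sigma_u;B_{2R}).
\]
\end{theo}

The next theorem shows that the nonlinear system responds to cancellations in the datum as the Laplacian does.

\begin{theo}[Hardy space estimate]\label{theo:Hardy}
Let $n\ge 2$, $m\ge1$, $p\ge2$, and let $u$ be a SOLA to~\eqref{eq:main} with $\mu\in\cH^1_\loc(\Omega)$. Then $\sigma_u\in W^{1,1}_\loc(\Omega)$ and for $B_{2R}\Subset\Omega$
\[
\int_{B_R}|D\sigma_u|+(\sigma_u)^\sharp_{R/4}\,dx\le c\int_{B_{3R/2}}\cN_{R/4}\mu\,dx+c\,R^nE(\sigma_u;B_{2R}),
\]
where $c=c(\data)$. In particular, for a SOLA we have $\mu\in\cH^1_\loc(\Omega)$ if and only if $D\sigma_u\in\cH^1_\loc(\Omega)$.
\end{theo}

\subsection{Local behaviour of very weak solutions}
We first record the vectorial version of the theorem of~\cite{AKM}, with the optimal modulus.

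\begin{coro}\label{coro:frac}
Under Assumption {\bf (A)} let $u$ be a SOLA to~\eqref{eq:main}, $B_{2R}\Subset\Omega$ and $0<|h|\le R/8$. Then
\[
\int_{B_{R/2}}|\sigma_u(x+h)-\sigma_u(x)|\,dx\le c\,|h|\log\frac R{|h|}\Big(|\mu|(B_{2R})+\frac1R\int_{B_{2R}}|\sigma_u|\,dx\Big)
\]
with $c=c(\data)$. Consequently $\sigma_u\in W^{s,1}_\loc(\Omega)$ for every $s<1$.
\end{coro}

The flux of the fundamental solution is a multiple of $x/|x|^n$. It shows that the logarithm cannot be dropped, and that weak-$L^1$ cannot be replaced by $L^1$ in Theorem~\ref{theo:CZ}~(ii).

In the conformal case, data in the Hardy space arise as Jacobians~\cite{CLMS}. Theorem~\ref{theo:Hardy} and the embedding $W^{1,1}\subset L^{n/(n-1),1}$ give the following.

\begin{coro}
Let $u\in W^{1,n}_\loc(\Omega,\R^m)$ solve~\eqref{eq:main} with $p=n$ and $\mu\in\cH^1_\loc(\Omega)$. Then $|Du|^{n-2}Du\in W^{1,1}_\loc(\Omega)$ and $Du\in L^{n,n-1}_\loc(\Omega)$.
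\end{coro}

\begin{rem}
The restriction $p>4-2\sqrt2$ enters only through the quadratic estimate in Lemma~\ref{lem:bdd}~(b). We do not know whether it can be removed for systems. We do not prove Theorem~\ref{theo:Hardy} for $p<2$, because Lemma~\ref{lem:trunc} needs $p\ge2$. Some upper bound on $\gamma$ is necessary already for planar $p$-harmonic functions with $p<2$, see~\cite[Remark~1.7]{DKM}, but our $q$ is not claimed to be sharp.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Constants $c$ may change from line to line and depend on $\data$, unless we say otherwise. We write $a\approx b$ when $a\le cb$ and $b\le ca$, and $p'=p/(p-1)$, $n'=n/(n-1)$. The Sobolev exponent we use is $pn'$, which is admissible for every $p>1$.

Let $T_k(\xi)=\min\{1,k/|\xi|\}\xi$ for $\xi\in\R^m$. For a Sobolev map $y$ we have, almost everywhere,
\begin{equation}\label{eq:DT}
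DT_ky=Dy\ \text{ on }\{|y|\le k\},\qquad DT_ky=\frac k{|y|}\,\Pi Dy\ \text{ on }\{|y|>k\},
\end{equation}
where $\Pi$ is the orthogonal projection onto $y^\perp$. The quasi-diagonal structure of the system is used through
\begin{equation}\label{eq:diag}
\opA(\xi):\Pi\xi=|\xi|^{p-2}|\Pi\xi|^2\ge0 .
\end{equation}
If $u$ is measurable and $T_ku\in W^{1,p}$ for all $k$, then $Du$ is defined as $DT_ku$ on $\{|u|<k\}$.

Directly from the definitions,
\begin{equation}\label{eq:weak}
[\mu]_{B_r}\le\frac{|\mu|(B_r)}{|B_r|},\qquad[\dv F]_{B_r}\le\frac1r\fint_{B_r}|F|\,dx,\qquad|f(x)|\le c\liminf_{r\to0}\,[f]_{B_r(x)},
\end{equation}
the last at Lebesgue points of $f$. Moreover,
\begin{equation}\label{eq:E}
E(F;B_r(x))\le2(s/r)^{n+1}E(F;B_s(y))\quad\text{if }\ B_r(x)\subset B_s(y).
\end{equation}

\subsection{The operator}
We recall (see e.g.~\cite{DE}) that
\begin{equation}\label{eq:A}
\begin{split}
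|\opA(\xi)-\opA(\zeta)|&\approx(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|,\\
(\opA(\xi)-\opA(\zeta)):(\xi-\zeta)&\approx|\opA(\xi)-\opA(\zeta)|\,|\xi-\zeta| .
\end{split}
\end{equation}
The map $x\mapsto r^{-1}(r\lambda)^{-1/(p-1)}u(x_0+rx)$ has flux $\sigma_u(x_0+rx)/(r\lambda)$ and datum $\mu(x_0+rx)/\lambda$. We call this \emph{scaling}. It sends $B_r(x_0)$ to $B_1$ and divides both $E(\sigma_u;\cdot)$ and $[\mu]$ by $\lambda$.

The excess $E$ does not control the mean value of the flux, so we also need shifts. On the compact set $\cP=\{(e,b)\in\R^{m\times n}\times[0,1]:|e|+b^{1/(p-1)}=1\}$ we define
\[
\opA_{e,b}(\zeta)=\frac{\opA(e+b\zeta)-\opA(e)}b\quad\text{if }b>0,\qquad\opA_{e,0}(\zeta)=\opA'(e)\zeta .
\]
This is a continuous function of $(e,b,\zeta)$. Given $\xi\in\R^{m\times n}$, put $e=\xi/(1+|\xi|)$ and $b=(1+|\xi|)^{1-p}$. Then
\begin{equation}\label{eq:shift}
u(x)=\xi x+(1+|\xi|)^{2-p}U(x)\quad\Longrightarrow\quad\sigma_u-\opA(\xi)=\opA_{e,b}(DU).
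\end{equation}

\begin{lem}\label{lem:shift}
Let $\alpha=\min\{p-1,1/(p-1)\}$. Each $\bar\opA=\opA_{e,b}$ is a bijection that fixes $0$ and satisfies the second line of~\eqref{eq:A}. On every bounded set the maps $\bar\opA$ and $\bar\opA^{-1}$ are $\alpha$-H\"older continuous, uniformly in $(e,b)\in\cP$. If $|\zeta'|\le N$ and $\tau>0$, then for all $\zeta$
\begin{equation}\label{eq:coerc}
|\zeta-\zeta'|+|\bar\opA(\zeta)-\bar\opA(\zeta')|\le\tau+c(N,\tau)\,(\bar\opA(\zeta)-\bar\opA(\zeta')):(\zeta-\zeta').
\end{equation}
\end{lem}

\begin{proof}
The first assertion follows from~\eqref{eq:A}. For $b>0$ we have $\bar\opA^{-1}(S)=(\opA^{-1}(\opA(e)+bS)-e)/b$. Fix a bounded set of $\zeta$ and $S$. For small $b$, the points $e+b\zeta$ and $\opA(e)+bS$ stay close to the unit sphere, where $\opA$ and $\opA^{-1}$ are smooth. For the remaining $b$ we use that $\opA$ and $\opA^{-1}$ are locally $\alpha$-H\"older continuous.

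If the left-hand side of~\eqref{eq:coerc} exceeds $\tau$, then by equicontinuity each of its two terms exceeds a positive constant depending on $N$ and $\tau$. Their sum is then bounded by a multiple of their product.
\end{proof}

\subsection{Auxiliary results}

\begin{lem}[{\cite[Lemma~6.1]{Giusti}}]\label{lem:absorb}
Let $\Phi:[r_0,r_1]\to[0,\infty)$ be bounded and let $\Phi(r)\le\frac12\Phi(s)+a_1+a_2(s-r)^{-\beta}$ for $r_0\le r<s\le r_1$, where $a_1,a_2\ge0$ and $\beta>0$. Then $\Phi(r_0)\le c(\beta)(a_1+a_2(r_1-r_0)^{-\beta})$.
\end{lem}

Suppose that $F^\sharp_R(x)<\infty$. Summing over dyadic radii shows that the means $(F)_{B_r(x)}$ converge to a value $F(x)$, and that
\begin{equation}\label{eq:Haj}
\fint_{B_r(x)}|F-F(x)|\,dy\le crF^\sharp_R(x),\qquad|F(x)-F(y)|\le c|x-y|\big(F^\sharp_R(x)+F^\sharp_R(y)\big)
\end{equation}
for $r\le R$ and $|x-y|\le R/2$. Hence $F$ is approximately differentiable a.e.\ on $\{F^\sharp_R<\infty\}$, with $|D_{\rm ap}F|\le cF^\sharp_R$. If $F^\sharp_R$ is integrable on a ball, then $F$ is of class $W^{1,1}$ there, see~\cite{Haj}.

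Let $O\subset\R^n$ be open and of finite measure. We use its Whitney decomposition~\cite[Chapter~VI]{Stein} into cubes $Q_i$ of side $\ell_i$ with
\[\operatorname{diam}Q_i\le\operatorname{dist}(Q_i,\R^n\setminus O)\le4\operatorname{diam}Q_i.\]
The cubes $Q_i^*=\frac98Q_i\subset O$ have bounded overlap. They support a partition of unity $\phi_i$ on $O$ with $\ell_i|D\phi_i|+\ell_i^2|D^2\phi_i|\le c$. We call $Q_j$ a neighbour of $Q_i$ if $Q_j^*$ meets $Q_i$. Then $\ell_j\approx\ell_i$ and $|Q_i^*\cap Q_j^*|\approx|Q_i|$.

For $\vp\in W^{1,p}(\R^n,\R^m)$ we define
\[
\vp^O=\vp+\sum_i\phi_i\big((\vp)_{Q_i^*}-\vp\big).
\]
By Poincar\'e's inequality the series converges in $W^{1,p}$, and $\sup_{Q_i}|D\vp^O|\le c\sum_j\fint_{Q_j^*}|D\vp|\,dx$, where the sum runs over the neighbours of $Q_i$. Thus
\begin{equation}\label{eq:Whit}
D\vp^O=D\vp\ \text{ a.e.\ off }O,\qquad\sum_i|Q_i|\sup_{Q_i}|D\vp^O|^p\le c\int_O|D\vp|^p\,dx .
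\end{equation}
The operator $\vp\mapsto\vp^O$ is linear and preserves Lipschitz maps. It enlarges supports by a distance of at most $c|O|^{1/n}$.

\subsection{Properties of solutions with bounded data}

\begin{lem}\label{lem:bdd}
Let $v\in W^{1,p}(B_{2\vr},\R^m)$ satisfy $-\dv\sigma_v=g\in L^\infty(B_{2\vr},\R^m)$, and let $\sigma_0\in\R^{m\times n}$.
\begin{enumerate}[\rm(a)]
\item For every $p>1$ the flux $\sigma_v$ is continuous and
\[\sup_{B_\vr}|\sigma_v-\sigma_0|\le c\fint_{B_{2\vr}}|\sigma_v-\sigma_0|\,dx+c\vr\|g\|_{L^\infty}.\]
\item Under Assumption {\bf (A)} there is $q=q(\data)>2$ such that $\sigma_v\in W^{1,q}_\loc(B_{2\vr})$. If $\vr=1/4$, then for $1/8\le r<s\le1/4$
\begin{equation}\label{eq:Lq}
\int_{B_r}\big((\sigma_v)^\sharp_{1/8}\big)^qdx\le c\int_{B_s}|g|^qdx+\frac c{(s-r)^{(n+1)q}}\Big(\int_{B_{1/2}}|\sigma_v-\sigma_0|\,dx\Big)^q .
\end{equation}
\end{enumerate}
\end{lem}

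\begin{proof}
(a) We use the Campanato estimate of Diening, Kaplick\'y and Schwarzacher~\cite[Section~5]{DKS}. It states that there is $\beta=\beta(\data)\in(0,1)$ such that a weak solution of $\dv\sigma_v=\dv F$ in $B_{2\vr}$ satisfies
\[[\sigma_v]_{C^{0,\beta}(B_\vr)}\le c\vr^{1-\beta}E(\sigma_v;B_{2\vr})+c[F]_{C^{0,\beta}(B_{2\vr})}.\]
We take for $F$ the gradient of the Newtonian potential of $g$. Then $[F]_{C^{0,\beta}}\le c\vr^{1-\beta}\|g\|_{L^\infty}$.

(b) Under Assumption {\bf (A)} we have $\sigma_v\in W^{1,2}_\loc$, by~\cite{CM18} for $m=1$ and by~\cite{BCDM} for $m\ge2$. We need their estimate with a constant subtracted from the flux, so we recall the computation.

Let $\sigma_i$ be the columns of $\sigma_v$. On the open set $\{\sigma_v\ne0\}$ the map $v$ is of class $W^{2,2}_\loc$. There we put $\omega=Dv/|Dv|$ and $d=D|Dv|$, and we find
\[
\sum_{i,j}D_j\sigma_i\cdot D_i\sigma_j=|Dv|^{2p-4}Q,\qquad Q=|D^2v|^2+2(p-2)|d|^2+(p-2)^2|\omega d|^2 .
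\]
For $p\ge2$ we have $Q\ge|D^2v|^2$. For $p<2$ write $|\omega d|^2=\vartheta|d|^2$. The symmetry of $D^2v$ gives $|d|^2\le\frac{1+\vartheta}2|D^2v|^2$, whence
\[Q\ge\Big(1-\tfrac12(2-p)(1+\vartheta)\big(2-(2-p)\vartheta\big)\Big)|D^2v|^2\ge\Big(1-\frac{(4-p)^2}8\Big)|D^2v|^2.\]
For $m=1$ and $p<2$, choosing $\omega$ as a coordinate direction shows that $Q\ge(p-1)^2|D^2v|^2$. Since $D\sigma_v=0$ a.e.\ on $\{\sigma_v=0\}$, in all cases $|D\sigma_v|^2\le c\sum_{i,j}D_j\sigma_i\cdot D_i\sigma_j$ a.e.

For a cutoff function $\eta$ and $\tau=\eta(\sigma_v-\sigma_0)$ we have $\int\sum_{i,j}D_j\tau_i\cdot D_i\tau_j\,dx=\int|\dv\tau|^2dx$. Expanding this identity and using Young's inequality, we get
\[
\int\eta^2|D\sigma_v|^2dx\le c\int\eta^2|g|^2+|D\eta|^2|\sigma_v-\sigma_0|^2\,dx .
\]
The Sobolev--Poincar\'e inequality and Gehring's lemma~\cite[Chapter~6]{Giusti} now provide $q>2$. Interpolation and Lemma~\ref{lem:absorb} replace the $L^2$ norm of $\sigma_v-\sigma_0$ by its $L^1$ norm. Thus on every ball $B$ with $2B\subset B_{2\vr}$
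\[\Big(\fint_B|D\sigma_v|^qdx\Big)^{1/q}\le c\Big(\fint_{2B}|g|^qdx\Big)^{1/q}+cE(\sigma_v;2B).\]
We sum over a covering of $B_{(r+s)/2}$ by balls of radius $(s-r)/8$ with bounded overlap. This bounds $\int_{B_{(r+s)/2}}|D\sigma_v|^qdx$ by the right-hand side of~\eqref{eq:Lq}. Finally, on $B_r$ Poincar\'e's inequality gives
\[(\sigma_v)^\sharp_{1/8}\le cM(\one_{B_{(r+s)/2}}|D\sigma_v|)+c(s-r)^{-n-1}\|\sigma_v-\sigma_0\|_{L^1(B_{1/2})},\]
and \eqref{eq:Lq} follows from the maximal theorem.
\end{proof}

\section{Measure data $\opA$-harmonic approximation}\label{sec:approx}

In this section $p>1$ and $m\ge1$ are arbitrary. The following theorem is modelled on~\cite[Theorem~4.1]{KM18} and~\cite[Theorem~4.1]{CYZG}, and on the linearization arguments of~\cite{KM18,CKW}. It is uniform with respect to shifts, and it does not require the data to be small in $L^1$.

\begin{theo}\label{theo:approx}
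Let $K\ge1$, $(e_j,b_j)\in\cP$, $b_j>0$, and $\opA_j=\opA_{e_j,b_j}$. Suppose that $U_j\in W^{1,p}(B_1,\R^m)$ satisfy
\[
-\dv\opA_j(DU_j)=f_j\in L^\infty(B_1,\R^m),\qquad\fint_{B_1}|\opA_j(DU_j)|\,dx\le K .
\]
Assume one of the following:
\begin{enumerate}[\rm(a)]
\item $(f_j)$ is bounded in $L^1(B_1)$ and tends to $0$ in the sense of distributions;
\item $|f_j|\le1$ for all $j$.
\end{enumerate}
Then, after passing to a subsequence and adding constants to $U_j$, we have $(e_j,b_j)\to(e,b)$ and there is a Lipschitz map $U$ on $B_{1/2}$ such that
\[
U_j\to U\ \text{ a.e.\ in }B_{1/2},\qquad\opA_j(DU_j)\to\opA_{e,b}(DU)\ \text{ in }L^1(B_{1/2}).
\]
Moreover $|\opA_{e,b}(DU)|\le cK$, where $c$ depends on $\data$ only.
\end{theo}

We prepare two lemmas. We write $B'=B_{7/8}$ and $B''=B_{13/16}$.

\begin{lem}[A priori estimates]\label{lem:apriori}
Let $(e,b)\in\cP$, $b>0$, $y\in W^{1,p}(B_1,\R^m)$ and $S=\opA(e+Dy)-\opA(e)$. Assume that $\dv S\in L^\infty$ and $\int_{B_1}|S|+|\dv S|\,dx\le Lb$. After adding a constant to $y$, for all $k>0$ and $\bar k=\max\{k,1\}$ we have
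\begin{equation}\label{eq:apriori}
\int_{B'}|DT_ky|^pdx\le cb\bar k,\quad|\{x\in B':|y|>k\}|\le c\Big(\frac{b\bar k}{k^p}\Big)^{n'},\quad\int_{B'}|S|^\varsigma dx\le cb .
\end{equation}
If $|e|\ge1/2$, then there is $Y\in W^{1,p}(B'',\R^m)$ such that
\begin{equation}\label{eq:lin}
|\{x\in B'':Y\ne y\}|\le cb,\qquad\|S-\opA'(e)DY\|_{L^t(B'')}\le cb^{1+\kappa}.
\end{equation}
Here $\varsigma\in(1,p]$, $1<t<\min\{p,n'\}$ and $\kappa>0$ depend on $n$ and $p$, while $c=c(\data,L)$.
\end{lem}

\begin{proof}
\textbf{Step 1. Truncated energy.} Let $G=\{|Dy|\le1\}$ and $H=B_1\setminus G$. On $H$ we have $|S|\approx|Dy|^{p-1}$, so $|H|\le cb$. Also $\int_G|Dy|\,dx\le cb$. Indeed, $|Dy|\le c|S|$ on $G$ if $|e|\ge1/2$, and otherwise $b\ge2^{1-p}$.

Testing with $\eta T_ky$, where $\eta\in C_c^\infty(B_1)$ and $0\le\eta\le1$, gives
\begin{equation}\label{eq:test}
\int\eta\,S:DT_ky\,dx\le c(\eta)\,kb .
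\end{equation}
On $\{|y|\le k\}$ the integrand is nonnegative. By~\eqref{eq:DT} and by~\eqref{eq:diag} with $\xi=e+Dy$,
\begin{equation}\label{eq:lower}
S:DT_ky\ge-\big(1+|S|+|DT_ky|\big)\quad\text{on }\{|y|>k\}.
\end{equation}
On $G$ we have the simpler bound $S:DT_ky\ge-|S|$.

Let $\eta=1$ on $B'$ and $\Theta=\sup_{k\ge1}k^{-1}\int_{\{|y|\le k\}}\eta|Dy|^pdx<\infty$. Summation over the sets $\{2^ik<|y|\le2^{i+1}k\}$ shows that $\int\eta|DT_ky|^pdx\le c\Theta k$ for $k\ge1$. For such $k$ we obtain
\[
\int_{\{|y|\le k\}}\eta|Dy|^pdx\le ckb+c\int_H\eta|DT_ky|\,dx\le ckb+cb^{1/p'}(\Theta k)^{1/p}.
\]
Hence $\Theta\le cb$. Since $|DT_ky|\le|DT_1y|$ for $k<1$, the first estimate in~\eqref{eq:apriori} holds for $y-a$, for every $a\in\R^m$.

\textbf{Step 2. Choice of the constant.} Call $k>0$ admissible if $|y-a|\le k$ on at least half of $B'$ for some $a$. Let $k_0$ be the infimum of the admissible numbers.

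Take an admissible $k$, the corresponding $a$, and $W=T_{3k}(y-a)$. By Step~1 and Poincar\'e's inequality, $|W-(W)_{B'}|\le\vr:=c(b\bar k)^{1/p}$ on more than half of $B'$. This set meets $\{|W|\le k\}$. If $\vr<k$, then $|W|<3k$ on it, so $W=y-a$ there and $\vr$ is admissible. In either case $k_0\le\vr$. Letting $k\downarrow k_0$, we conclude that $k_0\le cb^{1/p}$.

After adding a constant we thus have $|y|\le cb^{1/p}$ on half of $B'$. The Sobolev--Poincar\'e inequality gives $\|T_ky\|_{L^{pn'}(B')}\le c(bk)^{1/p}$ for $k\ge1$. This implies the second estimate in~\eqref{eq:apriori}.

\textbf{Step 3. Summability of the flux.} Let $1<\varsigma<p'$. The integral of $|S|^\varsigma$ over $B'\cap(G\cup\{|y|\le1\})$ is at most $cb$. For $k\ge1$, H\"older's inequality bounds the integral over $B'\cap H\cap\{k<|y|\le2k\}$ by
\[c(bk)^{\varsigma/p'}(bk^{1-p})^{n'(1-\varsigma/p')}.\]
The power of $b$ is at least $1$. The power of $k$ is negative for $\varsigma=1$, hence also for $\varsigma$ close to $1$. We sum over $k=2^i$.

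\textbf{Step 4. Linearization.} Let $|e|\ge1/2$. Define $\theta>0$ by $(1-p\theta)n'=1+\theta$, and put $k=b^\theta$, $Y=T_ky$ and $Z=\{x\in B':|y|>k\}$. By~\eqref{eq:apriori} and H\"older's inequality, for some $\kappa_1\in(0,\theta]$,
\[
|Z|\le cb^{1+\theta},\qquad\int_Z1+|S|+|DY|\,dx\le cb^{1+\kappa_1}.
\]
Now \eqref{eq:test} and~\eqref{eq:lower}, with $\eta\in C_c^\infty(B')$ equal to $1$ on $B''$, yield $\int_{B''\setminus Z}S:Dy\,dx\le cb^{1+\kappa_1}$.

Let $R=S-\opA'(e)DY$. Off $Z$ we have $|R|\le c\,S:Dy$. This follows from Taylor's formula where $|Dy|\le1/4$, and from $|R|\le c|Dy|^p$ elsewhere. Hence $\|R\|_{L^1(B'')}\le cb^{1+\kappa_1}$, while $\|R\|_{L^\varsigma(B'')}\le c$ by~\eqref{eq:apriori}. Interpolation gives~\eqref{eq:lin} for $t$ close to $1$.
\end{proof}

The second lemma excludes hidden singularities in the limit. Inequality~\eqref{eq:goal} in its proof is immediate for limits of solutions whose data tend to zero in $L^1$, which is the situation of~\cite{KM18,CYZG}. We have to derive it from the distributional formulation.

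\begin{lem}\label{lem:Weyl}
Let $u$ be a measurable map on a ball $B$ with $T_ku\in W^{1,p}(B,\R^m)$ for all $k$, and let $\sigma=\sigma_u$. Assume that $\sigma$ and $J:=\sigma:DT_1u$ are integrable, that $\dv\sigma=0$ in the sense of distributions, and that
\begin{equation}\label{eq:growth}
\int_{\{|u|\le k\}}|Du|^pdx\le Ck\quad\text{for }k\ge1 .
\end{equation}
Then $u\in W^{1,p}_\loc(B,\R^m)$.
\end{lem}

\begin{proof}
Here constants may depend on $u$ and on the cutoff functions, but not on $k$ or on the parameter $N$ below. Put $\rho=|u|$. By~\eqref{eq:DT}, we have $J=|Du|^p$ on $\{\rho\le1\}$, and on $\{\rho>1\}$
\[\rho J=|Du|^{p-2}|\Pi Du|^2=|Du|^p-|Du|^{p-2}|D\rho|^2.\]
Sobolev's inequality for $(\min\{\rho,2k\}-k)_+$ gives $|\{\rho>k\}|\le ck^{(1-p)n'}$ for $k\ge1$. Our aim is to prove that
\begin{equation}\label{eq:goal}
\int_{\{\rho\le l\}}\eta|Du|^pdx\le\int|\sigma|\min\{\rho,l\}|D\eta|\,dx
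\end{equation}
for $l\ge1$ and $0\le\eta\in C_c^\infty(B)$.

\textbf{Step 1. The exceptional set.} Fix $\chi\in C_c^\infty(B)$, $0\le\chi\le1$. Choose $\beta\in(0,p-1)$ so small that $(1+\beta)(p-1)\le apn'$, where $a=(p-1-\beta)/p$. For large $k$ let
\[\varpi=\max\{1,\rho/k\},\qquad z=\chi(\varpi^a-1).\]
Dyadic summation of~\eqref{eq:growth} and of the bound for $|\{\rho>k\}|$ gives
\begin{equation}\label{eq:weighted}
\int_B|Du|^p\varpi^{-1-\beta}dx\le ck,\qquad\|z\|_{W^{1,p}(\R^n)}^p\le ck^{1-p}.
\end{equation}
Let $O=O_k$ be the union of all open balls on which the mean value of $z^{pn'}$ exceeds $1$. Then $|O_k|\to0$ as $k\to\infty$, and $z\le1$ a.e.\ off $O$.

We claim that there is $\zeta_k$ with
\begin{equation}\label{eq:zeta}
0\le\zeta_k\le1,\qquad\zeta_k=1\text{ on }O_k,\qquad\|\zeta_k\|^p_{W^{1,p}(\R^n)}\le ck^{1-p}.
\end{equation}
By the Sobolev--Poincar\'e inequality, each ball $B_r$ in the definition of $O$ satisfies $(z)_{B_r}>1/2$ or $r^{n-p}\le c\int_{B_r}|Dz|^pdx$. On the balls of the first kind $Mz\ge2^{-n-1}$.

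Among the balls of the second kind we select disjoint ones whose fivefold dilates cover them all. Let $\eta_i$ be standard cutoff functions equal to $1$ on these dilates. Then $\sum_i\|\eta_i\|_{W^{1,p}}^p\le c\|Dz\|_{L^p}^p$. Since $M$ is bounded on $W^{1,p}(\R^n)$ by~\cite{Kin}, the function $\zeta_k=\max\{\min\{1,2^{n+1}Mz\},\sup_i\eta_i\}$ satisfies~\eqref{eq:zeta}.

\textbf{Step 2. Admissible test functions.} Each Whitney cube $Q_i$ of $O$ lies in a ball of comparable size that is not contained in $O$. Hence $\fint_{Q_i}z^{pn'}dx\le c$. If $\chi=1$ on $Q_i$, H\"older's inequality yields
\begin{align*}
\Big(\fint_{Q_i}|\sigma|\,dx\Big)^{p'}&\le\fint_{Q_i}\frac{|Du|^p}{\varpi^{1+\beta}}\,dx\,\Big(\fint_{Q_i}\varpi^{(1+\beta)(p-1)}dx\Big)^{\frac1{p-1}}\\
&\le c\fint_{Q_i}\frac{|Du|^p}{\varpi^{1+\beta}}\,dx .
\end{align*}
Fix a compact subset of the interior of $\{\chi=1\}$, and let $\vp\in W^{1,p}$ be supported in it. For $k$ large, \eqref{eq:Whit} and~\eqref{eq:weighted} give
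\begin{equation}\label{eq:onO}
\int_O|\sigma||D\vp^O|\,dx\le ck^{1/p'}\|D\vp\|_{L^p(O)}.
\end{equation}
On $\{\chi=1\}\setminus O$ we have $\rho\le ck$, so $\sigma\in L^{p'}$ there. Thus $\vp\mapsto\int\sigma:D\vp^O dx$ is continuous in $W^{1,p}$. It vanishes for smooth $\vp$, because $\vp^O$ is then Lipschitz with compact support in $B$. By mollification,
\begin{equation}\label{eq:adm1}
\int\sigma:D\vp^O\,dx=0 .
\end{equation}
Suppose in addition that $\vp$ is bounded and vanishes on $\{\rho>l\}$ for some $l$. The map $(1-\zeta_k)\vp$ vanishes on $O_k$, so it equals its own modification. We insert it in~\eqref{eq:adm1} and let $k\to\infty$. Since $\sigma\in L^{p'}(\{\rho\le l\})$, by~\eqref{eq:zeta} we get
\begin{equation}\label{eq:adm2}
\int\sigma:D\vp\,dx=0 .
\end{equation}
As $\chi$ was arbitrary, \eqref{eq:adm2} holds for all such $\vp$ with compact support in $B$.

\textbf{Step 3. A logarithmic estimate.} Fix $N\ge1$ and let $k$ be so large that $\tau=e^{-N}k\ge1$. Put
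\[\zeta=\chi\zeta_k,\qquad g(s)=\big((s+\tau)^{1-p}-(k+\tau)^{1-p}\big)_+,\]
and use $\zeta^pg(\rho)T_1u$ in~\eqref{eq:adm2}. Since $\min\{\rho,1\}|Du|^{p-2}|D\rho|^2\ge|Du|^p-(\rho+\tau)J$, we obtain
\[
(p-1)\int_{\{\rho<k\}}\frac{\zeta^p|Du|^p}{(\rho+\tau)^p}\,dx\le p\tau^{1-p}\int\zeta^pJ\,dx+p\int_{\{\rho<k\}}\frac{\zeta^{p-1}|Du|^{p-1}}{(\rho+\tau)^{p-1}}|D\zeta|\,dx .
\]
We apply Young's inequality and~\eqref{eq:zeta}, and note that $\int\zeta^pJ\,dx\to0$ as $k\to\infty$. For the function $\theta=\min\{1,N^{-1}\log_+(\rho/\tau)\}$ we have $|D\theta|\le2N^{-1}(\rho+\tau)^{-1}|Du|\one_{\{\rho<k\}}$. Hence
\begin{equation}\label{eq:log}
\limsup_{k\to\infty}\,k^{1/p'}\|D\theta\|_{L^p(O_k\cap\{\chi=1\})}\le c/N .
\end{equation}

\textbf{Step 4. Proof of \eqref{eq:goal}.} Let $\vp=\eta T_lu$, and let $\chi=1$ near the support of $\eta$. On $\{\rho>l\}$ we have $DT_lu=lDT_1u$. In particular $\sigma:D\vp$ is integrable. For every $\ve>0$, on the same set,
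\[\rho^p|DT_1u|^p=|\Pi Du|^p\le\ve|Du|^p+c(\ve)\rho J.\]
Together with~\eqref{eq:growth} this gives
\[\int_{\{\rho>\tau\}}|DT_1u|^pdx\le\tau^{1-p}\Big(c\ve+c(\ve)\int_{\{\rho>\tau\}}J\,dx\Big).\]
Since also $|\{\rho>\tau\}|=o(\tau^{1-p})$, for fixed $N$ we get
\begin{equation}\label{eq:angle}
k^{1/p'}\|D\vp\|_{L^p(\{\rho>\tau\})}\to0\quad\text{as }k\to\infty .
\end{equation}
We add \eqref{eq:adm2} for $(1-\theta)\vp$ and \eqref{eq:adm1} for $\theta\vp$. The result is
\[
\int(1-\theta\one_O)\,\sigma:D\vp\,dx=\int_O\sigma:\big(\vp\otimes D\theta-D(\theta\vp)^O\big)dx .
\]
Recall that $D\theta=0$ off $\{\rho<k\}$ and $\theta=0$ off $\{\rho>\tau\}$. By~\eqref{eq:growth} and~\eqref{eq:onO}, the modulus of the right-hand side is at most
\[ck^{1/p'}\big(\|D\theta\|_{L^p(O\cap\{\chi=1\})}+\|D\vp\|_{L^p(\{\rho>\tau\})}\big).\]
We let $k\to\infty$ and then $N\to\infty$. By~\eqref{eq:log} and~\eqref{eq:angle} we obtain $\int\sigma:D\vp\,dx=0$. In view of~\eqref{eq:diag} this implies~\eqref{eq:goal}.

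\textbf{Step 5. Bootstrap.} Suppose that $\int_{\{\rho\le k\}}|Du|^pdx\le ck^\nu$ for $k\ge1$ on each ball compactly contained in $B$, with some $\nu\in(0,1]$. On such balls $|\{\rho>k\}|\le ck^{(\nu-p)n'}$ by Sobolev's inequality. H\"older's inequality then gives
\[\int_{\{k<\rho\le2k\}}|\sigma|\,dx\le ck^{\nu-1-2\nu_0},\qquad\nu_0=\frac1{2p'(n-1)}.\]
Let $\nu_1=(\nu-\nu_0)_+$. We use $\min\{k,l\}\le l^{\nu_1}k^{1-\nu_1}$ in~\eqref{eq:goal} and sum over dyadic $k$. This yields the same hypothesis with $\nu_1$ in place of $\nu$. Starting from $\nu=1$, we reach $\nu=0$ in finitely many steps. Then $(T_ku)$ is bounded in $W^{1,p}_\loc(B)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:approx}]
We may assume that $(e_j,b_j)\to(e,b)$. Lemma~\ref{lem:apriori} applies to $y_j=b_jU_j$, with $L$ independent of $j$.

\textbf{Step 1. The case $b=0$.} Let $Y_j$ be as in~\eqref{eq:lin} and $W_j=(Y_j-(Y_j)_{B''})/b_j$. Then
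\[\opA_j(DU_j)=\opA'(e_j)DW_j+R_j,\qquad R_j\to0\ \text{ in }L^t(B'').\]
Thus $(W_j)$ is bounded in $W^{1,1}(B'')$ and precompact in $L^t(B'')$. For $\eta\in C_c^\infty(B'')$,
\[
-\dv\big(\opA'(e_j)D(\eta W_j)\big)=\eta f_j-\opA_j(DU_j)D\eta+\dv\big(\eta R_j-\opA'(e_j)(W_j\otimes D\eta)\big).
\]
Since $t<n'$, the right-hand sides are precompact in $W^{-1,t}(B'')$. The operators on the left converge to a strongly elliptic operator with constant coefficients. The latter is an isomorphism from $W^{1,t}_0(B'')$ onto $W^{-1,t}(B'')$ by the linear $L^t$ theory; see e.g.~\cite[Chapter~7]{GM}.

Hence a subsequence of $W_j$ converges in $W^{1,t}(B_{3/4})$ to some $U$, and $\opA_j(DU_j)\to\opA'(e)DU$ in $L^1(B_{3/4})$. Up to a constant, $U_j=W_j$ outside a set of measure at most $cb_j$. So a further subsequence of $U_j$ converges to $U$ a.e.

\textbf{Step 2. The case $b>0$.} Let $u_j=e_jx+y_j$ and $\sigma_j=\sigma_{u_j}$. By~\eqref{eq:apriori}, $(\sigma_j)$ is bounded in $L^\varsigma(B')$. Moreover $\int_{B'}|DT_ku_j|^pdx\le ck$ for $k\ge1$, and $|\{x\in B':|u_j|>k\}|\to0$ as $k\to\infty$, uniformly in $j$. Along a subsequence, $u_j\to u$ a.e.\ in $B'$ and $T_ku_j\rightharpoonup T_ku$ in $W^{1,p}(B')$ for all $k$.

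We show that $Du_j\to Du$ in measure, by a variant of the arguments of~\cite{DHM,KM18,CYZG}. Let $w$ be a Lipschitz map, $h_j=u_j-w$ and $h=u-w$. Take $0\le\eta\in C_c^\infty(B')$ and $k\in(0,1)$ with $|\{|h|=k\}|=0$. By~\eqref{eq:diag},
\[\sigma_j:DT_kh_j\ge-k|h_j|^{-1}|\sigma_j||Dw|\quad\text{on }\{|h_j|>k\}.\]
Let $I_j=(\sigma_j-\opA(Dw)):Dh_j\ge0$. We test with $\eta T_kh_j$ and obtain
\[
\limsup_{j\to\infty}\int_{\{|h_j|\le k\}}\eta I_j\,dx\le ck+c\Big\|\frac k{|h|}\one_{\{|h|>k\}}\Big\|_{L^{\varsigma'}(B')}-\int_{\{|h|\le k\}}\eta\,\opA(Dw):Dh\,dx ,
\]
with $c$ independent of $k$. The right-hand side tends to $0$ with $k$, because $Dh=0$ a.e.\ on $\{h=0\}$. Consequently $\int_{\{h=0\}}\eta\min\{I_j,1\}\,dx\to0$. By~\eqref{eq:A}, $Du_j\to Du$ in measure on $\{u=w\}$.

The Lusin approximation of the Sobolev maps $T_ku$ lets us choose $w$ so that $B'\setminus\{u=w\}$ has arbitrarily small measure. Thus $Du_j\to Du$ in measure, and a.e.\ along a subsequence. It follows that $\sigma_j\to\sigma_u$ in $L^1(B')$. We put $U=(u-ex)/b$.

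\textbf{Step 3. Regularity of the limit.} Under (b), Lemma~\ref{lem:bdd}~(a) applied to $e_jx+b_jU_j$ gives $|\opA_j(DU_j)|\le cK$ on $B_{1/2}$, and this passes to the limit.

Under (a) we have $\dv\opA_{e,b}(DU)=0$ in $B_{3/4}$, and $\int_{B_{3/4}}|\opA_{e,b}(DU)|\,dx\le cK$. If $b=0$, the bound on $B_{1/2}$ is the interior estimate for systems with constant coefficients.

If $b>0$, we test the system for $u_j$ with $\eta T_1u_j$, where $\eta$ is a cutoff function. This bounds the nonnegative functions $\sigma_j:DT_1u_j$ in $L^1(B'')$. By Fatou's lemma $\sigma_u:DT_1u\in L^1(B'')$, and Lemma~\ref{lem:Weyl} shows that $u\in W^{1,p}(B_{3/4})$. Now Lemma~\ref{lem:bdd}~(a), with $g=0$ and $\sigma_0=\opA(e)$, gives $|\opA_{e,b}(DU)|\le cK$ on $B_{1/2}$.

In all cases $U$ is Lipschitz on $B_{1/2}$ by Lemma~\ref{lem:shift}.
\end{proof}

\section{Proof of Calder\'on--Zygmund estimates}\label{sec:proofs}

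\subsection{Comparison estimate}
Let $\lambda>0$. We say that $u,v\in W^{1,p}(B,\R^m)$ form a \emph{$\lambda$-pair} in a ball $B$ if
\[
-\dv\sigma_u=f\in L^\infty(B,\R^m),\qquad-\dv\sigma_v=\lambda z,\qquad|z|\le1,\quad z\cdot(u-v)=|u-v| .
\]
The conditions on $v$ form the Euler--Lagrange system of~\eqref{eq:pen}. The next proposition is our substitute for the $L^1$-contraction.

\begin{prop}\label{prop:comp}
For every $K\ge1$ there is $\ve=\ve(\data,K)\in(0,1]$, and for every $L\ge1$ there is $\delta=\delta(\data,K,L)>0$, with the following property. Let $(u,v)$ be a $\lambda$-pair in $B_r$ such that
\[
E(\sigma_v;B_r)\le K\lambda,\qquad\fint_{B_r}|f|\,dx\le L\lambda,\qquad[f]_{B_r}\le\delta\lambda .
\]
Then
\[
\fint_{B_r}|\sigma_u-\sigma_v|\,dx\le\ve\lambda r\quad\Longrightarrow\quad\fint_{B_{r/4}}|\sigma_u-\sigma_v|\,dx\le\ve\lambda\frac r4 .
\]
\end{prop}

\begin{proof}
By scaling we may take $r=\lambda=1$. The number $\ve$ is fixed below in terms of $\data$ and $K$. Suppose that for some $L$ the implication fails for pairs $(u_j,v_j)$ with $\delta=1/j$. In this proof constants depend on $\data$ and $K$, but not on $L$.

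We apply the shift~\eqref{eq:shift} to both maps, with $\opA(\xi_j)=(\sigma_{v_j})_{B_1}$. The resulting maps $U_j$ and $V_j$ satisfy conditions (a) and (b) of Theorem~\ref{theo:approx}, respectively. Along a subsequence we find $d_j\in\R^m$, maps $U,V$ with Lipschitz constant at most $c$, and $\bar\opA=\opA_{e,b}$ such that on $B_{1/2}$
\[
U_j-V_j-d_j\to U-V\ \text{ a.e.},\qquad\sigma_{u_j}-\sigma_{v_j}\to\Sigma:=\bar\opA(DU)-\bar\opA(DV)\ \text{ in }L^1 .
\]
We may assume that $U-V$ has mean value zero and that $z_j\rightharpoonup z$ weakly$^*$ in $L^\infty$. Then
\begin{equation}\label{eq:limit}
\dv\Sigma=z\quad\text{in }B_{1/2},\qquad\int_{B_{1/2}}|\Sigma|\,dx\le c\ve .
\end{equation}
We will use that a bounded Lipschitz map $F$ on $B_s$, $1/4\le s\le1/2$, satisfies
\begin{equation}\label{eq:interp}
\sup_{B_s}|F|\le c\,\|F\|_{L^1(B_s)}^{1/(n+1)},
\end{equation}
with $c$ depending on $\|F\|_{W^{1,\infty}}$. Lemma~\ref{lem:shift} gives $|DU-DV|\le c|\Sigma|^\alpha$. By Poincar\'e's inequality and~\eqref{eq:interp}, $|U-V|\le\omega:=c\ve^{\alpha/(n+1)}$.

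Suppose that $|d_j|\ge4\omega$ for infinitely many $j$. Along a subsequence $d_j/|d_j|\to\nu$. Since $z_j$ is the direction of $U_j-V_j$, we have $\liminf_jz_j\cdot\nu\ge1/3$ a.e. Hence $z\cdot\nu\ge1/3$ in $B_{1/2}$. For small $\ve$ this contradicts~\eqref{eq:limit}, as we see by testing with a fixed cutoff function times $\nu$.

We may therefore assume that $d_j\to d$. The map $H=U-V+d$ then satisfies $|H|\le5\omega$ and $z\cdot H=|H|$.

By Lemma~\ref{lem:shift}, $\Sigma:DH\ge c^{-1}|\Sigma|^{1+1/\alpha}$. We test~\eqref{eq:limit} with $\eta^2H$, where $\eta$ is a cutoff function between $B_r$ and $B_s$ and $1/4\le r<s\le1/2$. Young's inequality and~\eqref{eq:interp} give
\[
\int_{B_r}|H|\,dx\le\frac c{(s-r)^2}\int_{B_s}|H|^{1+\alpha}dx\le\frac c{(s-r)^2}\Big(\int_{B_s}|H|\,dx\Big)^{1+\frac\alpha{n+1}} .
\]
If $\ve$, and hence $\omega$, is small enough, De~Giorgi's iteration~\cite[Lemma~7.1]{Giusti} shows that $H=0$ in $B_{1/4}$. So $\sigma_{u_j}-\sigma_{v_j}\to0$ in $L^1(B_{1/4})$, which is a contradiction.
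\end{proof}

\subsection{Estimates on concentric balls}
From now on Assumption {\bf (A)} is in force. The essential point below is that $C_0$ does not depend on $K$ or $L$.

\begin{prop}\label{prop:dens}
There is $C_0=C_0(\data)$ such that for all $K,L\ge1$ one can find $\delta=\delta(\data,K,L)>0$ with the following property. Let $u\in W^{1,p}(B_1,\R^m)$ and $-\dv\sigma_u=f\in L^\infty$, and assume that
\[
E(\sigma_u;B_1)\le1,\quad\fint_{B_1}|f|\,dx\le L,\quad[f]_{B_1}\le\delta,\quad|\{x\in B_{1/4}:\cN_{1/8}f>\delta\}|\le\delta .
\]
Then
\begin{equation}\label{eq:dens}
|\{x\in B_{1/8}:(\sigma_u)^\sharp_{1/8}>K\}|\le C_0K^{-q}.
\end{equation}
\end{prop}

\begin{proof}
Fix $K$ and $L$, and let $u_j$, $f_j$ satisfy the assumptions with $\delta=1/j$. It is enough to prove~\eqref{eq:dens} for all large $j$ in a subsequence. The constants $c$ below depend on $\data$ only.

A constant $K_0=K_0(\data)\ge1$ is chosen in Step~3. Put $K_1=K_0+2\cdot4^{n+1}$ and $\lambda=K/K_1$. We may assume $\lambda\ge1$, since otherwise \eqref{eq:dens} is trivial.

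\textbf{Step 1. The comparison maps.} We apply the shift~\eqref{eq:shift} with $\opA(\xi_j)=(\sigma_{u_j})_{B_1}$, and then Theorem~\ref{theo:approx}~(a). On $B=B_{1/2}$ we have, after adding constants, $U_j\to U$ a.e.\ and
\[\sigma_{u_j}-\opA(\xi_j)\to S=\opA_{e,b}(DU)\quad\text{in }L^1.\]
Here $\dv S=0$ and $|S|+|DU|\le c$.

Let $v_j$ minimize the convex and coercive functional
\[
v\mapsto\int_B\tfrac1p|Dv|^p-(\opA(\xi_j)+S):Dv+\lambda|v-u_j|\,dx
\]
over all of $W^{1,p}(B,\R^m)$, with no boundary condition. Let $V_j$ be its shift. There is $z_j$ with $|z_j|\le1$ and $z_j\cdot(U_j-V_j)=|U_j-V_j|$ such that
\begin{equation}\label{eq:EL}
\int_B\big(\opA_j(DV_j)-S\big):D\vp\,dx=\lambda\int_Bz_j\cdot\vp\,dx\quad\text{for all }\vp\in W^{1,p}(B,\R^m).
\end{equation}
As $\dv S=0$, the maps $u_j,v_j$ form a $\lambda$-pair in $B$.

We take $\vp_j=V_j-U$ in~\eqref{eq:EL}. Observe that
\[z_j\cdot\vp_j\le-|\vp_j|+2\min\{|\vp_j|,|U_j-U|\}.\]
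Since $U_j\to U$ in measure, the inequalities of H\"older and Sobolev bound the integral of the minimum by $o(1)(1+\|\vp_j\|_{W^{1,1}})$. Moreover, $\opA_j(DU)\to S$ uniformly. With $I_j=(\opA_j(DV_j)-\opA_j(DU)):D\vp_j$ we arrive at
\[
\int_BI_j+\lambda|\vp_j|\,dx\le o(1)\big(1+\|\vp_j\|_{W^{1,1}(B)}\big).
\]
By~\eqref{eq:coerc} with $\tau=1$, the left-hand side tends to $0$. By~\eqref{eq:coerc} with small $\tau$, we get $\opA_j(DV_j)\to S$ in $L^1(B)$. Thus for $\Sigma_j=\sigma_{u_j}-\sigma_{v_j}$ and large $j$,
\begin{equation}\label{eq:start}
\|\Sigma_j\|_{L^1(B)}\to0,\qquad\|\sigma_{v_j}-\opA(\xi_j)\|_{L^1(B)}\le c .
\end{equation}

\textbf{Step 2. Coincidence of the fluxes.} Choose $L_1\ge1$, independent of $j$, such that $|\{M(\one_{B_1}|f_j|)>L_1\}|\le\lambda^{-q}$. Set
\begin{align*}
Z&=\{x\in B_{1/4}:\ M(\one_{B_1}|f_j|)>L_1\ \text{ or }\ \cN_{1/8}f_j>1/j\},\\
G&=\{x\in B_{1/4}:\ (\sigma_{v_j})^\sharp_{1/8}>K_0\lambda\}.
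\end{align*}
For large $j$ we have $|Z|\le2\lambda^{-q}$.

Let $x\in B_{1/4}\setminus(G\cup Z)$, and let $j$ be large, independently of $x$. The hypotheses of Proposition~\ref{prop:comp} with the parameters $K_0$ and $L_1$ hold on all the balls $B_{r_i}(x)$, $r_i=4^{-i}/8$. By~\eqref{eq:start}, the inequality $\fint_{B_{r_i}(x)}|\Sigma_j|\,dy\le\ve\lambda r_i$ is true for $i=0$. By induction it is true for every $i$. Therefore
\[
\sup_{0<r\le1/8}\frac1r\fint_{B_r(x)}|\Sigma_j|\,dy\le4^{n+1}\lambda .
\]
This has two consequences. First,
\begin{equation}\label{eq:off}
(\sigma_{u_j})^\sharp_{1/8}\le K_1\lambda=K\quad\text{on }B_{1/4}\setminus(G\cup Z).
\end{equation}
Second, $\Sigma_j=0$ on this set. By Lemma~\ref{lem:bdd}, $\Sigma_j$ is a continuous Sobolev map, so $\dv\Sigma_j=0$ a.e.\ on $\{\Sigma_j=0\}$. In view of~\eqref{eq:weak}, for large $j$ we get $\lambda|z_j|=|f_j|\le c/j\le1$ a.e.\ on $B_{1/4}\setminus(G\cup Z)$.

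\textbf{Step 3. Absorption.} For $1/8\le r\le1/4$ let
\[\Phi(r)=\int_{B_r}\big((\sigma_{v_j})^\sharp_{1/8}\big)^qdx,\]
which is finite by~\eqref{eq:Lq}. By Step~2 and Chebyshev's inequality,
\[\int_{B_s}|\lambda z_j|^qdx\le c+\lambda^q|Z|+\lambda^q|G\cap B_s|\le c+K_0^{-q}\Phi(s).\]
Now \eqref{eq:Lq} and~\eqref{eq:start} give
\[
\Phi(r)\le c_1K_0^{-q}\Phi(s)+c(s-r)^{-(n+1)q}\qquad\text{for }\tfrac18\le r<s\le\tfrac14,
\]
where $c_1=c_1(\data)$. We choose $K_0$ so that $c_1K_0^{-q}\le1/2$. Lemma~\ref{lem:absorb} yields $\Phi(1/8)\le c$. Hence $|(G\cup Z)\cap B_{1/8}|\le c\lambda^{-q}$, and \eqref{eq:dens} follows from~\eqref{eq:off}.
\end{proof}

In the Hardy space case the datum need not have bounded averages. We reduce to Proposition~\ref{prop:dens} by a Lipschitz truncation of the flux, which is constructed in the Appendix.

\begin{lem}\label{lem:trunc}
Let $p\ge2$, $u\in W^{1,p-1}(B_4,\R^m)$, $\Lambda>0$, and $O=\{x\in B_3:(\sigma_u)^\sharp_1>\Lambda\}$. Assume that $|O|\le c_0$, where $c_0=c_0(n)>0$ is small. Then there is $w\in W^{1,\infty}(B_1,\R^m)$ such that $\sigma_w$ is $c\Lambda$-Lipschitz in $B_1$, and $\Sigma=\sigma_u-\sigma_w$ satisfies
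\begin{equation}\label{eq:trunc}
\int_{B_1}|\Sigma|\,dx\le c\Lambda|O|^{1+\frac1n},\qquad\frac1r\fint_{B_r(x)}|\Sigma|\,dy\le c\Lambda\Big(\frac{|O\cap B_{2r}(x)|}{|B_{2r}|}\Big)^{1+\frac1n}
\end{equation}
whenever $x\notin O$ and $B_r(x)\subset B_1$.
\end{lem}

\begin{coro}\label{coro:dens}
Let $u$ be a SOLA to~\eqref{eq:main} in a neighbourhood of $\overline{B_4}$ with $E(\sigma_u;B_1)\le1/2$, and let $K,L\ge1$. The inequality
\begin{equation}\label{eq:dens2}
|\{x\in B_{1/8}:(\sigma_u)^\sharp_{1/8}>2K\}|\le(C_0+1)K^{-q}
\end{equation}
holds in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $|\mu|(\overline{B_1})\le\delta$, where $\delta=\delta(\data,K)>0$;
\item $p\ge2$, $\mu\in L^1$, and
\[|\{x\in B_3:(\sigma_u)^\sharp_1>\Lambda\}|\le L/\Lambda,\qquad|\{x\in B_1:\cN_2\mu>\delta\}|\le\delta,\]
where $\Lambda\ge1$ and $\delta>0$ depend on $\data$, $K$ and $L$.
\end{enumerate}
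\end{coro}

\begin{proof}
(a) Let $\delta$ be small. By~\eqref{eq:weak} and the weak type estimate for $M$, Proposition~\ref{prop:dens} with $L=1$ applies to the approximating solutions $u_j$ for large $j$. Since $\sigma_{u_j}\to\sigma_u$ in $L^1(B_1)$, we have $(\sigma_u)^\sharp_{1/8}\le\liminf_j(\sigma_{u_j})^\sharp_{1/8}$ in $B_{1/8}$. The claim follows from Fatou's lemma.

(b) Let $\Lambda$ be large and $\delta=1/\Lambda$. Take $O$, $w$ and $\Sigma$ from Lemma~\ref{lem:trunc}, and put $f=-\dv\sigma_w=\mu+\dv\Sigma$. Then $|f|\le c\Lambda$ in $B_1$. At density points of $B_1\setminus O$, \eqref{eq:weak} and~\eqref{eq:trunc} give $|f|\le c\,\cN_2\mu$ a.e. Hence
\[\int_{B_1}|f|\,dx\le c\delta+c\Lambda(|O|+\delta)\le cL,\]
with $c$ independent of $\Lambda$.

All limits in the rest of the proof are taken as $\Lambda\to\infty$, and they are uniform in $u$. We have $\|\Sigma\|_{L^1(B_1)}\le cL^{1+1/n}\Lambda^{-1/n}\to0$. Also $[\mu]_{B_1}\le c\inf_{B_1}\cN_2\mu\le c\delta$. So $[f]_{B_1}\to0$, and $E(\sigma_w;B_1)\le1$ for large $\Lambda$.

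The set $Z=\{M\one_O>\Lambda^{-(2n+1)/(2n+2)}\}$ contains $O$, and $|Z|\le cL\Lambda^{-1/(2n+2)}\to0$. On $B_{1/4}\setminus Z$, estimate~\eqref{eq:trunc} gives
\[
\cN_{1/8}f\le\cN_2\mu+c\Lambda^{-1/(2n)},\qquad(\sigma_u)^\sharp_{1/8}\le(\sigma_w)^\sharp_{1/8}+c\Lambda^{-1/(2n)} .
\]
For large $\Lambda$ we can thus apply Proposition~\ref{prop:dens} to $w$, with the parameters $K$ and $cL$. This gives~\eqref{eq:dens2}.
\end{proof}

\subsection{Proofs of Theorems~\ref{theo:CZ}, \ref{theo:max} and~\ref{theo:Hardy}}
By scaling we take $R=1$. We write
\[h=(\sigma_u)^\sharp_{1/4},\qquad E_0=E(\sigma_u;B_2),\qquad\phi_r(\lambda)=|\{x\in B_r:h>\lambda\}|.\]

\begin{proof}[Proof of Theorem~\ref{theo:max}]
Let $1\le r<s\le3/2$ and $\lambda>\lambda_0:=c(s-r)^{-n-1}E_0$. By~\eqref{eq:E} we can choose $c$ so that $E(\sigma_u;B_\vr(x))<\lambda$ for $x\in B_r$ and $(s-r)/200\le\vr\le1/2$.

For $x\in B_r$ with $h(x)>\lambda$, let $\vr_x$ be the largest $\vr\le1/2$ with $E(\sigma_u;B_\vr(x))=\lambda$. Vitali's lemma provides disjoint balls $B^i=B_{\vr_i}(x_i)$ of this kind such that the balls $5B^i$ cover $\{x\in B_r:h>\lambda\}$. By construction and by~\eqref{eq:E}, they have the following properties:
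\begin{itemize}
\item $160B^i\Subset B_s$ and $E(\sigma_u;40B^i)\le\lambda$;
\item $h>2^{-n-3}\lambda$ on $B^i$;
\item $E(\sigma_u;B_\vr(y))\le2^{n+2}\lambda$ for $y\in5B^i$ and $5\vr_i<\vr\le1/4$.
\end{itemize}
Let $K\ge2^n$. By the last property, $h>4K\lambda$ at a point of $5B^i$ only if $(\sigma_u)^\sharp_{5\vr_i}>4K\lambda$ there.

We scale $40B^i$ to $B_1$ with the factor $2\lambda$. We call $i$ \emph{good} if the scaled solution satisfies~\eqref{eq:dens2}, and \emph{bad} otherwise. For good $i$ we have $|\{x\in5B^i:h>4K\lambda\}|\le cK^{-q}|B^i|$. Summing over $i$, we obtain
\begin{equation}\label{eq:goodl}
\phi_r(4K\lambda)\le cK^{-q}\phi_s(2^{-n-3}\lambda)+5^n\sum_{i\ \mathrm{bad}}|B^i| .
\end{equation}
By Corollary~\ref{coro:dens}~(a), on every bad ball $h_\mu:=M(\one_{B_{3/2}}|\mu|)>\delta_1\lambda$, where $\delta_1=\delta_1(\data,K)>0$. So the last sum is at most $|\{x\in B_{3/2}:h_\mu>\delta_1\lambda\}|$.

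For $N>0$ put $\Phi(r)=\|\min\{h,N\}\|_{L^{\gamma,t}(B_r)}$. We multiply the $1/\gamma$-th power of~\eqref{eq:goodl} by $4K\lambda$ and take the norm in $L^t(d\lambda/\lambda)$ over $\lambda_0<\lambda<N/(4K)$. For $\lambda\le\lambda_0$ we use $\phi_r\le|B_2|$. We get
\[
\Phi(r)\le cK^{1-q/\gamma}\Phi(s)+c(K)\big(\|h_\mu\|_{L^{\gamma,t}(B_{3/2})}+(s-r)^{-n-1}E_0\big),
\]
where the constants also depend on $\gamma$ and $t$. Since $\gamma<q$, we can fix $K$ so that the first coefficient is at most $1/2$. We apply Lemma~\ref{lem:absorb} on $[5/4,3/2]$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:CZ}]
We use Theorem~\ref{theo:max} with $(\gamma,t)$ equal to $(\gamma,\gamma)$, $(1,\infty)$ and $(1,1)$, respectively. The operator $M$ is bounded on $L^\gamma$, from measures to $L^{1,\infty}$, and locally from $L\log L$ to $L^1$. The assertions follow from the facts recalled after~\eqref{eq:Haj}.
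\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:Hardy}]
Let $P=E_0+\|\cN_{1/4}\mu\|_{L^1(B_{3/2})}$. By~\eqref{eq:weak} we have $|\mu|\le c\,\cN_{1/4}\mu$ a.e. Hence Theorem~\ref{theo:max} gives
\begin{equation}\label{eq:weak1}
\lambda\,\phi_{5/4}(\lambda)\le cP\quad\text{for all }\lambda>0 .
\end{equation}
We return to~\eqref{eq:goodl} with $1\le r<s\le5/4$, and we now use Corollary~\ref{coro:dens}~(b) with a parameter $L$. Put
\[G_1=\{x\in B_s:h>2\Lambda\lambda\},\qquad G_2=\{x\in B_s:\cN_{1/4}\mu>2\delta\lambda\}.\]
On a bad ball we have either $M\one_{G_1}>c^{-1}L/\Lambda$ everywhere or $M\one_{G_2}>c^{-1}\delta$ everywhere. By the weak type estimate for $M$,
\[
\phi_r(4K\lambda)\le cK^{-q}\phi_s(2^{-n-3}\lambda)+c\,\frac\Lambda L\,\phi_s(2\Lambda\lambda)+\frac c\delta\,|\{x\in B_s:\cN_{1/4}\mu>2\delta\lambda\}| .
\]
Let $\Phi(r)=\int_0^N\phi_r(\lambda)\,d\lambda$. We multiply the last inequality by $4K$ and integrate it over $\lambda_0<\lambda<N/(4K)$. By~\eqref{eq:weak1}, $\int_N^{\Lambda N}\phi_s\,d\lambda\le cP\log\Lambda$. Therefore
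\[
\Phi(r)\le c\Big(K^{1-q}+\frac KL\Big)\Phi(s)+c(K,L)(s-r)^{-n-1}P .
\]
We choose first $K$ and then $L$ so that the first coefficient is at most $1/2$. Lemma~\ref{lem:absorb} and the limit $N\to\infty$ give $\|h\|_{L^1(B_1)}\le cP$. Thus $\sigma_u\in W^{1,1}(B_1)$ and $|D\sigma_u|\le ch$.

Finally, \eqref{eq:weak} gives $\cN_{1/4}(D\sigma_u)\le ch$. A covering argument then shows that $D\sigma_u\in\cH^1_\loc(\Omega)$. The converse implication is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:frac}]
By scaling we may assume that $R=1$ and that the bracket on the right-hand side equals $1$. Let $F=(\sigma_u)^\sharp_{1/4}$. Theorem~\ref{theo:max} gives $|\{x\in B_1:F>\lambda\}|\le c/\lambda$. We apply Lemma~\ref{lem:apriori} with $(e,b)=(0,1)$ to the approximating solutions on $B_{3/2}$. By Fatou's lemma, $\|\sigma_u\|_{L^\varsigma(B_1)}\le c$.

Let $N=|h|^{-\varsigma'}$. By~\eqref{eq:Haj}, the points where $F(x)\le N$ and $F(x+h)\le N$ contribute at most
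\[c|h|\int_{B_1}\min\{F,N\}\,dx\le c|h|\log N.\]
The remaining points form a set of measure at most $c/N$. By H\"older's inequality they contribute at most $cN^{-1/\varsigma'}=c|h|$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:trunc}]
The set $O$ is open, since $(\sigma_u)^\sharp_1$ is lower semicontinuous. We use its Whitney cubes $Q_i$ near $B_2$. They are small if $c_0$ is small, so there are points $y_i\in B_3\setminus O$ with $\operatorname{dist}(y_i,Q_i)\le c\ell_i$. With $x_i$ the center of $Q_i$, we define on $B_2$
\[
P_i(x)=(u)_{Q_i^*}+(Du)_{Q_i^*}(x-x_i),\qquad w=u+\sum_i\phi_i(P_i-u).
\]
By Poincar\'e's inequality the series converges in $W^{1,1}(B_2)$. We have $Dw=Du$ a.e.\ off $O$, and $w=\sum_i\phi_iP_i$ in $O$.

Fix $Q_i$. Let $\sigma_u(y_i)=\opA(\xi)$ be the value from~\eqref{eq:Haj}. The function $g(s)=(|\xi|+s)^{p-2}s$ is increasing, doubling and, as $p\ge2$, convex. By~\eqref{eq:A}, $|\opA(\zeta)-\opA(\xi)|\approx g(|\zeta-\xi|)$.

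Define $b$ by $g(b)=\Lambda\ell_i$. From~\eqref{eq:Haj} and Jensen's inequality we get, for every neighbour $Q_j$ of $Q_i$,
\[
\fint_{Q_j^*}|\sigma_u-\opA(\xi)|\,dx\le c\Lambda\ell_i,\qquad\fint_{Q_j^*}|Du-\xi|\,dx\le cb .
\]
Hence $|DP_j-\xi|\le cb$ and $\fint_{Q_j^*}|u-P_j|\,dx\le cb\ell_i$. Comparing the affine maps on $Q_i^*\cap Q_j^*$, we find $|P_j-P_i|\le cb\ell_i$ on $Q_i$. Therefore $|Dw-\xi|+\ell_i|D^2w|\le cb$ on $Q_i$. It follows that on $Q_i$
\begin{equation}\label{eq:cube}
|\sigma_w-\sigma_u(y_i)|\le c\Lambda\ell_i,\qquad|D\sigma_w|\le c(|\xi|+b)^{p-2}\frac b{\ell_i}=c\Lambda .
\end{equation}
Off $O$ we represent $\sigma_w$ by the values $\sigma_u(y)$ from~\eqref{eq:Haj}. For $x\in Q_i$ and $y\notin O$ we have $|x-y|\ge\ell_i$. So \eqref{eq:Haj} and~\eqref{eq:cube} give $|\sigma_w(x)-\sigma_w(y)|\le c\Lambda|x-y|$ whenever $y\notin O$ and $x$ is near $y$. Together with the gradient bound in~\eqref{eq:cube}, this shows that $\sigma_w$ is $c\Lambda$-Lipschitz in $B_1$. In particular $Dw$ is bounded.

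The first inequality in~\eqref{eq:cube} also yields $\int_{Q_i}|\Sigma|\,dx\le c\Lambda|Q_i|^{1+1/n}$, and $\Sigma=0$ a.e.\ off $O$. Summing over $i$ gives the first estimate in~\eqref{eq:trunc}. If $x\notin O$, every cube that meets $B_r(x)$ has diameter less than $r$, so it lies in $O\cap B_{2r}(x)$. Summing over these cubes gives the second one.
\end{proof}

\end{document}
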